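\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\ii}{\mathbf i}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Strong colouring of claw-free graphs]{The strong colouring conjecture for claw-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The strong colouring conjecture says that a graph of maximum degree $\Delta$ remains $2\Delta$-colourable after vertex-disjoint cliques of order at most $2\Delta$ are added to it. In this paper we prove the conjecture for claw-free graphs and every $\Delta$. We also show that $(5/3+o(1))\Delta$ can replace $2\Delta$ for these graphs, and that $(3/2+o(1))\Delta$ can do so for line graphs of multigraphs, even for list colouring. The method yields a sharp bound as well: if $p$ is a prime greater than $m+2e$, then the union of a graph with components of order at most $m$ and a graph of maximum degree at most $e$ is strongly $(p-1)$-choosable. We combine the Combinatorial Nullstellensatz with a reduction modulo $p$ of the norm formula for nonsymmetric Jack polynomials.
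\end{abstract}

\maketitle

\section{Introduction}

A finite simple graph $H$ is \emph{strongly $r$-colourable} if, whenever pairwise disjoint sets of at most $r$ vertices are turned into cliques, the resulting graph has a proper $r$-colouring. When these sets partition the vertices and have exactly $r$ elements each, every colour class is an \emph{independent transversal}, that is, an independent set with one vertex in each part. The least such $r$ is the \emph{strong chromatic number} $s\chi(H)$. Up to conventions about isolated vertices, this notion is due to N. Alon \cite{A88} and M. R. Fellows \cite{Fe}. If the resulting graph can always be properly coloured from arbitrary lists of $r$ colours, then $H$ is \emph{strongly $r$-choosable}.

Let $\Delta\ge1$ be the maximum degree of $H$. In 1992 Alon \cite{A92} proved that $s\chi(H)=O(\Delta)$. P. E. Haxell, who had shown in \cite{H01} that parts of size $2\Delta$ guarantee one independent transversal, obtained $s\chi(H)\le3\Delta-1$ in 2004 \cite{H04} and
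\[
s\chi(H)\le\Bigl(\frac{11}4+o(1)\Bigr)\Delta
\]
in 2008 \cite{H08}. The following folklore conjecture was recorded by R. Aharoni, E. Berger and R. Ziv \cite{ABZ}, who proved its fractional version.

\begin{conjecture}[Strong Colouring Conjecture]\label{conj}
Every graph of maximum degree $\Delta\ge1$ is strongly $2\Delta$-colourable.
\end{conjecture}

M. Axenovich and R. Martin \cite{AM} confirmed this for graphs with at most $6\Delta$ vertices. A. Lo and N. Sanhueza-Matamala \cite{LS} proved it asymptotically when $\Delta$ is linear in the number of vertices. For partial results on $\Delta=2$, see \cite{MP}.

A graph is \emph{$K_{1,k+1}$-free} if it has no induced star with $k+1$ leaves, and \emph{claw-free} if it is $K_{1,3}$-free. Line graphs of multigraphs and graphs of maximum degree two are claw-free. Aharoni, Alon and Berger \cite{AAB} showed that in a claw-free graph, parts of size about $3\Delta/2$ guarantee one independent transversal. That result does not provide a partition into independent transversals.

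\begin{example}\label{ex1}
If $H$ contains $K_{a,b}$ as a subgraph, with $a,b\ge1$, then $s\chi(H)\ge a+b$. Indeed, for $r<a+b$ we can create a clique of order $r+1$ by adding a clique of order at most $r$ on each side. Thus $K_{\Delta,\Delta}$ shows that the bound in Conjecture \ref{conj} cannot be lowered.

Now take two copies of the disjoint union of $k$ cliques of order $t$, and add all edges between the copies. This graph is $K_{1,k+1}$-free and has $\Delta=(k+1)t-1$. Its strong chromatic number is at least $2kt=2k(\Delta+1)/(k+1)$.
\end{example}

Polynomials entered the subject when H. Fleischner and M. Stiebitz \cite{FS} solved the cycle-plus-triangles problem by the method of Alon and M. Tarsi \cite{AT}. We need that method in the following form.

\medskip
\noindent\textbf{Combinatorial Nullstellensatz} (Alon \cite{A99}).
\emph{Suppose that a polynomial $P$ over a field contains, with nonzero coefficient, a monomial $x_1^{k_1}\cdots x_n^{k_n}$ of degree $\deg P$. Then $P$ does not vanish identically on any grid $A_1\times\cdots\times A_n$ with $|A_i|>k_i$ for all $i$.}
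\medskip

Our main result settles Conjecture \ref{conj} for claw-free graphs.

\begin{theorem}\label{main}
Every claw-free graph $H$ of maximum degree $\Delta\ge1$ is strongly $2\Delta$-colourable. Moreover, $H$ is strongly $(p-1)$-choosable for each prime $p>5\Delta/3+1$. In particular,
\[
s\chi(H)\le\Bigl(\frac53+o(1)\Bigr)\Delta .
\]
\end{theorem}

The proof rests on two further theorems, for which we need some notation. Let $p$ be an odd prime and $\N=\{0,1,2,\ldots\}$. For a finite family $d=(d_v)$ in $\N$, let $\cP(d)$ be the space of polynomials over $\F_p$ having degree at most $d_v$ in the variable $x_v$ for each $v$. If there are $m$ variables and all $d_v$ equal $e$, we write $\cP_m(e)$. The symbol $D$ always denotes the sum of the partial derivatives with respect to the variables of the space at hand. A linear form $\lambda$ on $\cP(d)$ is \emph{invariant} if $\lambda\circ D=0$. We put
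\[
W(x_1,\ldots,x_m)=\prod_{1\le i<j\le m}(x_j-x_i).
\]

\begin{theorem}\label{division}
Let $p$ be an odd prime, and let $m\ge2$ and $e\ge0$ be integers with $m+2e=p-1$. Then there is a linear map $T:\cP_m(e+m-1)\to\cP_m(e)$ such that
\[
TD=DT\qquad\text{and}\qquad T(Wf)=f\quad\text{for all }f\in\cP_m(e).
\]
\end{theorem}

Consider the following two operations on a graph. Degrees $d(v)$ and neighbourhoods $N(v)$ refer to the graph just before the operation.
\begin{itemize}
\item[(R1)] Delete an edge $uv$ with $d(u)+d(v)\le p-1$.
\item[(R2)] Delete all edges inside a vertex set $K$ such that
\[
|K|+2|N(v)\setminus K|\le p-1\qquad\text{for all }v\in K.
\]
\end{itemize}
We call a graph \emph{$p$-reducible} if some sequence of these operations deletes all its edges.

\begin{theorem}\label{criterion}
For any odd prime $p$, every $p$-reducible graph is strongly $(p-1)$-choosable.
\end{theorem}

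\begin{remark}
Operation (R1) alone reduces every graph when $p>2\Delta$, but it cannot start on a $\Delta$-regular graph when $p<2\Delta$. It is (R2), supplied by Theorem \ref{division}, that lets us use smaller primes and so reach every $\Delta$ in Theorem \ref{main}. We do not settle Conjecture \ref{conj} for general graphs. Nor do we determine the best asymptotic constant for claw-free graphs, which by Example \ref{ex1} lies between $4/3$ and $5/3$.
\end{remark}

We record three applications of Theorem \ref{criterion}.

\begin{corollary}\label{stars}
Let $H$ have maximum degree $\Delta\ge1$, let $k$ be a positive integer, and let $p$ be a prime. Then $H$ is strongly $(p-1)$-choosable in each of the following cases.

{\rm (i)} $H$ is $K_{1,k+1}$-free and $p>\bigl(2-\frac1{2^k-1}\bigr)\Delta+1$.

{\rm (ii)} Every neighbourhood in $H$ is a union of $k$ cliques and $p>\bigl(2-\frac1k\bigr)\Delta+1$.
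\end{corollary}

Part (ii) applies to line graphs of hypergraphs of rank $k$, with repeated edges allowed. For line graphs of multigraphs it gives the bound $(3/2+o(1))\Delta$.

\begin{corollary}\label{mixed}
Let $H$ be the union of a graph whose components have at most $m$ vertices and a graph of maximum degree at most $e$. Then $H$ is strongly $(p-1)$-choosable for every prime $p>m+2e$.
\end{corollary}

\begin{example}
Let $m$ be an even divisor of $2e$, and put $a=m/2+e$. The graph $K_{a,a}$ is the union of vertex-disjoint copies of $K_{m/2,m/2}$ and an $e$-regular graph. By Example \ref{ex1} its strong chromatic number is at least $m+2e$. So Corollary \ref{mixed} is sharp for such $m$ and $e$ whenever $m+2e+1$ is prime, and it is asymptotically sharp for all such $m$ and $e$.
\end{example}

F. Galvin \cite{Ga} proved that a bipartite multigraph of maximum degree $d$ can be edge-coloured from lists of size $d$. Our last corollary allows further conflicts between edges.

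\begin{corollary}\label{conflicts}
Let $G$ be a bipartite multigraph with degrees at most $a$ on one side and at most $b$ on the other. Suppose that some pairs of edges are declared to be in conflict, each edge lying in at most $e$ such pairs. If $p>\max\{a,\,b+2e\}$ is a prime, then from any lists of size $p-1$ we can choose a proper edge-colouring of $G$ in which conflicting edges have different colours.
\end{corollary}

Theorems \ref{division} and \ref{criterion} are proved in Sections 2 and 3 respectively. Section 4 contains the proofs of the corollaries and of Theorem \ref{main}. In Section 5 we weaken the hypothesis of Corollary \ref{stars}(i) so that chordal graphs and disk graphs are covered.

\section{Proof of Theorem \ref{division}}

Define a linear form $\omega$ on $\cP_2(p-2)$ by
\begin{equation}\label{omega}
\omega(x^iy^j)=\begin{cases}1/(i+1)&\text{if }i+j=p-2,\\0&\text{otherwise.}\end{cases}
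\end{equation}

\begin{lemma}\label{inv}
The form $\omega$ is invariant.
\end{lemma}

\begin{proof}
Let $0\le i,j\le p-2$. If $i+j\ne p-1$, then $\omega(D(x^iy^j))=0$ by degree. If $i+j=p-1$, then $i,j\ge1$ and
\[
\omega(D(x^iy^j))=\frac ii+\frac j{i+1}=0
\]
in $\F_p$.
\end{proof}

Call a rational number a \emph{$p$-unit} if it is a quotient of two integers prime to $p$. For $0\le i,j\le p-2$ put
\[
w(i,j)=\begin{cases}2/(i-j)&\text{if }i+j=p-2,\\0&\text{otherwise.}\end{cases}
\]
If $i+j=p-2$, then $i-j=2(i+1)-p$. Hence the nonzero numbers $w(i,j)$ are $p$-units, and $w(i,j)$ reduces modulo $p$ to $\omega(x^iy^j)$.

Fix $m$ and $e$ as in Theorem \ref{division}, and note that $m$ is even. On the rational polynomials of degree at most $p-2$ in each of $x_1,\ldots,x_m$, define a linear form $\Lambda$ by the Pfaffian
\begin{equation}\label{Lambda}
\Lambda(x_1^{\alpha_1}\cdots x_m^{\alpha_m})=\Pf\bigl(w(\alpha_i,\alpha_j)\bigr)_{1\le i,j\le m}.
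\end{equation}

The next lemma is an instance of N. G. de Bruijn's integration method \cite{dB}. In the integrals below, $\ii=\sqrt{-1}$, $x_j=\exp(\ii\theta_j)$, and $\theta$ ranges over $[0,2\pi)^m$.

\begin{lemma}\label{bruijn}
There is a constant $c\ne0$ such that
\[
\Lambda(Wh)=c\int h(x)\,(x_1\cdots x_m)^{-e}\,|W(x)|\,d\theta
\]
for every $h\in\Q[x_1,\ldots,x_m]$ of degree at most $2e$ in each variable.
\end{lemma}

\begin{proof}
For distinct $\theta_1,\ldots,\theta_m$ we have
\[
S(\theta):=\prod_{i<j}\sgn(\theta_j-\theta_i)=\Pf\bigl(\sgn(\theta_j-\theta_i)\bigr)_{1\le i,j\le m},
\]
since both sides are alternating and equal $1$ when $\theta_1<\cdots<\theta_m$. If $a$ is half an odd integer, then $\exp(2\pi\ii a)=-1$, and so
\[
\int_0^{2\pi}\sgn(t-s)\exp(\ii as)\,ds=\frac{2\exp(\ii at)}{\ii a}\qquad(0\le t<2\pi).
\]
Let $0\le\alpha_j\le p-2$ and $a_j=\alpha_j-(p-2)/2$. Each $a_j$ is half an odd integer, and $a_i=(\alpha_i-\alpha_j)/2$ when $a_i+a_j=0$. Therefore
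\[
\int_0^{2\pi}\!\!\int_0^{2\pi}\sgn(t-s)\exp(\ii a_is+\ii a_jt)\,ds\,dt=\frac{4\pi}{\ii}\,w(\alpha_i,\alpha_j).
\]
Expanding the Pfaffian for $S$ and integrating term by term, we find that
\begin{equation}\label{integral}
\int S(\theta)f(x)\exp\Bigl(-\ii\,\frac{p-2}2\sum_j\theta_j\Bigr)d\theta=\Bigl(\frac{4\pi}{\ii}\Bigr)^{m/2}\Lambda(f)
\end{equation}
for all $f$ in the domain of $\Lambda$. On the other hand,
\[
S(\theta)W(x)\exp\Bigl(-\ii\,\frac{m-1}2\sum_j\theta_j\Bigr)
=S(\theta)\prod_{i<j}2\ii\sin\frac{\theta_j-\theta_i}2=\ii^{\binom m2}|W(x)|.
\]
As $p-2=(m-1)+2e$, the lemma follows from \eqref{integral} with $f=Wh$.
\end{proof}

We are thus led to the inner product
\[
\langle f,g\rangle=\frac{\int f(x)\overline{g(x)}\,|W(x)|\,d\theta}{\int|W(x)|\,d\theta}.
\]
Its orthogonal polynomials are the nonsymmetric Jack polynomials with parameter $2$. Their norms go back to E. M. Opdam \cite{O}. We quote the combinatorial form of the formula given by T. H. Baker and P. J. Forrester \cite{BF}; see also \cite[Chapter 12]{Fo}.

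\begin{lemma}[\cite{O,BF}]\label{jack}
There are pairwise orthogonal polynomials $E_\eta$ $(\eta\in\N^m)$ and a partial order $\prec$ on $\N^m$ with the following properties.

{\rm (i)} $E_\eta-x^\eta$ is a linear combination of monomials $x^\nu$ with $\nu\prec\eta$. If $\nu\prec\eta$, then the decreasing rearrangement of $\nu$ is dominated by that of $\eta$; in particular $\max_i\nu_i\le\max_i\eta_i$.

{\rm (ii)} We have
\begin{equation}\label{norm}
\langle E_\eta,E_\eta\rangle=\prod_{i=1}^m\prod_{j=1}^{\eta_i}
\frac{\bigl(2(\eta_i-j+1)+l_{ij}\bigr)\,(2j+m-l_i')}{\bigl(2(\eta_i-j+1)+l_{ij}+1\bigr)\,(2j+m-1-l_i')},
\end{equation}
where
\begin{align*}
l_{ij}&=|\{k>i:\ j\le\eta_k\le\eta_i\}|+|\{k<i:\ j\le\eta_k+1\le\eta_i\}|,\\
l_i'&=|\{k>i:\ \eta_k>\eta_i\}|+|\{k<i:\ \eta_k\ge\eta_i\}|.
\end{align*}
\end{lemma}

Let $\bar\Lambda$ be the reduction of $\Lambda$ modulo $p$, a linear form on $\cP_m(p-2)$. By \eqref{Lambda} it is a signed sum of tensor products of copies of $\omega$, one for each perfect matching of the variables. Hence $\bar\Lambda$ is invariant by Lemma \ref{inv}.

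\begin{lemma}\label{nondeg}
The bilinear form $B(f,g)=\bar\Lambda(Wfg)$ on $\cP_m(e)$ is nondegenerate.
\end{lemma}

\begin{proof}
Put $M=\Lambda(W\cdot(x_1\cdots x_m)^e)$. The right-hand side of \eqref{Lambda} is alternating in $\alpha_1,\ldots,\alpha_m$, and $w(e+i,e+j)\ne0$ exactly when $i+j=m-1$. Thus
\[
M=m!\,\Pf\bigl(w(e+i,e+j)\bigr)_{0\le i,j<m}=\pm\, m!\prod_{i=1}^{m/2}\frac2{2i-1},
\]
which is a $p$-unit because $m<p$.

Let $I=\{0,\ldots,e\}^m$, and for $\beta\in I$ write $\beta^*=(e-\beta_1,\ldots,e-\beta_m)$. Lemma \ref{bruijn} gives
\[
\Lambda(Wx^\alpha x^{\beta^*})=M\langle x^\alpha,x^\beta\rangle\qquad(\alpha,\beta\in I).
\]
By Lemma \ref{jack}(i), the families $(x^\eta)_{\eta\in I}$ and $(E_\eta)_{\eta\in I}$ are related by a unitriangular matrix. Consequently
\begin{equation}\label{gram}
\det\bigl(\Lambda(Wx^\alpha x^{\beta^*})\bigr)_{\alpha,\beta\in I}=M^{|I|}\prod_{\eta\in I}\langle E_\eta,E_\eta\rangle .
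\end{equation}
For $\eta\in I$, the indices in \eqref{norm} satisfy $1\le j\le\eta_i\le e$ and $0\le l_{ij},l_i'\le m-1$. So each of the four factors there is a positive integer not exceeding $2e+m=p-1$, and the determinant \eqref{gram} is a $p$-unit. Its reduction modulo $p$ is the determinant of $B$ with respect to the bases $(x^\alpha)$ and $(x^{\beta^*})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{division}]
If $h\in\cP_m(e+m-1)$ and $g\in\cP_m(e)$, then $hg\in\cP_m(p-2)$. By Lemma \ref{nondeg} there is a unique $Th\in\cP_m(e)$ with
\[
B(Th,g)=\bar\Lambda(hg)\qquad\text{for all }g\in\cP_m(e).
\]
The map $T$ is linear and satisfies $T(Wf)=f$. Since $DW=0$ and $\bar\Lambda$ is invariant, we have $B(Df,g)=-B(f,Dg)$. Hence
\[
B(TDh,g)=\bar\Lambda((Dh)g)=-\bar\Lambda(h\,Dg)=-B(Th,Dg)=B(DTh,g)
\]
for all $g$, which gives $TD=DT$.
\end{proof}

\section{Proof of Theorem \ref{criterion}}

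For a graph $H$ with degree family $d=(d_v)$, fix an orientation of the edges and put
\[
F_H=\prod_{uv\in E(H)}(x_u-x_v).
\]
Modulo $p$ this polynomial lies in $\cP(d)$, and $DF_H=0$. We say that $H$ is \emph{good} if all $d_v\le p-2$ and some invariant form $\lambda$ on $\cP(d)$ has $\lambda(F_H)\ne0$.

Edgeless graphs are good, and isolated vertices do not affect goodness. A spanning subgraph $H'$ of a good graph $H$ is good, as the invariant form $f\mapsto\lambda(f\cdot F_H/F_{H'})$ shows. So all subgraphs of a good graph are good.

\begin{lemma}\label{edge}
Let $a,b$ be positive integers with $a+b\le p-1$. There is a linear map $T:\cP(a,b)\to\cP(a-1,b-1)$ which commutes with $D$ and satisfies $T((x-y)f)=f$.
\end{lemma}

\begin{proof}
Since $a+b<p$, the coefficients of the powers of $t$ in $(x-t)^{a+b}$ form a basis of $\cP_1(a+b)$. Define $\sigma:\cP_1(a+b)\to\cP(a,b)$ by comparing the coefficients of the powers of $t$ in
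\[
\sigma\bigl((x-t)^{a+b}\bigr)=(x-t)^a(y-t)^b.
\]
On both $(x-t)^{a+b}$ and $(x-t)^a(y-t)^b$ the operator $D$ acts as $-\partial/\partial t$, so $\sigma$ commutes with $D$. Also $(\sigma f)(x,x)=f(x)$. We may therefore take
\[
Th=\frac{h(x,y)-\sigma(h(x,x))}{x-y}.\qedhere
\]
\end{proof}

\begin{lemma}\label{good}
Every $p$-reducible graph is good.
\end{lemma}

\begin{proof}
Suppose that one operation turns $H$ into a good graph $H'$. We must show that $H$ is good.

\emph{Case} 1. The operation is (R1), applied to $uv$.

Here $d_u,d_v\le p-2$. Apply the map $T$ of Lemma \ref{edge}, with $a=d_u$ and $b=d_v$, to the variables $x_u,x_v$, and leave the other variables alone. This map commutes with $D$ and sends $F_H$ to $\pm F_{H'}$. Composing it with an invariant form that does not vanish at $F_{H'}$, we see that $H$ is good.

\emph{Case} 2. The operation is (R2), applied to a nonempty set $K$.

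If $|K|$ is odd, add a new isolated vertex to the graph and to $K$. The inequalities in (R2) survive because $p-1$ is even. Put $m=|K|$ and $e=(p-1-m)/2$. In $H'$ the set $K$ is independent and its vertices have degree at most $e$.

Attach new leaves, one at a time, until every vertex of $K$ has degree exactly $e$. The resulting graph $H_1$ is good by Case 1. Let $H_2$ arise from $H_1$ by making $K$ a clique. In $H_2$ the vertices of $K$ have degree $e+m-1\le p-2$, and
\[
F_{H_2}=\pm W(x_v:v\in K)\,F_{H_1}.
\]
Using the map of Theorem \ref{division} on the variables of $K$, we conclude as in Case 1 that $H_2$ is good. Hence so is its subgraph $H$.
\end{proof}

The next lemma expresses a standard fact of modular representation theory: the tensor square of a Jordan block of size $p-1$ is trivial up to free summands. The number $p-1$ plays a similar role in D. G. Glynn's theorem on Latin squares \cite{Gl} and in the coloured Tverberg theorem of \cite{BMZ}.

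\begin{lemma}\label{rankone}
Let $\lambda,\mu$ be invariant forms on $\cP_{2n}(p-2)$, and let $f,h\in\cP_{2n}(p-2)$ satisfy $Df=Dh=0$. Then
\[
\lambda(f)\mu(h)=\lambda(h)\mu(f).
\]
\end{lemma}

\begin{proof}
We have $D^p=0$ on all our spaces. Call a $D$-stable space \emph{free} if all Jordan blocks of $D$ on it have size $p$.

For $1\le j\le p-2$, the polynomial $D^{p-1}(x^{p-2}y^j)$ is homogeneous of degree $j-1$, and its coefficient of $y^{j-1}$ is $(p-1)!\,j\ne0$. So $D$ has at least $p-2$ blocks of size $p$ on $\cP_2(p-2)$. This space has dimension $p(p-2)+1$, whence
\[
\cP_2(p-2)=\F_pu\oplus Q\qquad\text{with $Du=0$ and $Q$ free.}
\]
Let $J$ be a block with basis $q,Dq,\ldots,D^{p-1}q$, and let $U$ be any of our spaces. For $g\in U$, the component of $D^{p-1}(q\otimes g)$ in $D^{p-1}q\otimes U$ is $D^{p-1}q\otimes g$. Thus $D^{p-1}$ has rank at least $\dim U$ on $J\otimes U$, and $J\otimes U$ is free.

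It follows that $\cP_{2n}(p-2)$ is the direct sum of $\F_pu^{\otimes n}$ and a free space. In a free space the kernel of $D$ lies in the image of $D$. Hence, modulo the image of $D$, both $f$ and $h$ are multiples of $u^{\otimes n}$, and the identity follows.
\end{proof}

\begin{lemma}\label{kernel}
Let $d,d'\in\N$ with $d+d'=p-2$, and let $f\in\cP_1(d)$. With $\omega$ acting on the variables $x,y$, we have
\[
\omega\bigl(f(x)(x-y)^{d'}(z-y)^d\bigr)=(-1)^{d'+1}\,d!\,d'!\,f(z).
\]
\end{lemma}

\begin{proof}
By linearity let $f=x^a$ with $0\le a\le d$. By \eqref{omega}, the value of $\omega$ at an integer form $h(x,y)$ of degree $p-2$ is the reduction of $\int_0^1h(t,1)\,dt$. The left-hand side is therefore
\[
\binom da(-1)^{d-a}z^a\int_0^1t^a(t-1)^{d'}dt
=\binom da(-1)^{d-a+d'}\frac{a!\,d'!}{(p-1-(d-a))!}\,z^a.
\]
Now use $j!\,(p-1-j)!\equiv(-1)^{j+1}\pmod p$ with $j=d-a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
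Let $H$ be $p$-reducible, and let disjoint sets of at most $p-1$ vertices be given. After adding isolated vertices, enlarging the sets and adding further sets, we may assume that they form a partition $V_1,\ldots,V_k$ of the vertex set $V$ with all $|V_i|=p-1$. Put $n=|V|$. By Lemma \ref{good}, all degrees $d_v$ are at most $p-2$, and there is an invariant form $\lambda$ on $\cP(d)$ with $\lambda(F_H)\ne0$.

Introduce variables $x_v,y_v,z_v$ for $v\in V$. Letting $\lambda$ act on the variables $z_v$, define
\[
g(x,y)=\lambda\Bigl(\prod_{v\in V}(x_v-y_v)^{p-2-d_v}(z_v-y_v)^{d_v}\Bigr).
\]
The product is annihilated by the sum of all $3n$ partial derivatives, and $\lambda$ is invariant, so $Dg=0$. Hence $f=F_H(x)g(x,y)$ lies in $\cP_{2n}(p-2)$ and satisfies $Df=0$. Let $\Omega$ be the invariant form obtained by applying $\omega$ to each pair $(x_v,y_v)$. By Lemma \ref{kernel},
\begin{equation}\label{first}
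\Omega(f)=\pm\lambda(F_H)\prod_{v\in V}d_v!\,(p-2-d_v)!\ne0.
\end{equation}

Next put
\[
\Pi=\prod_{i=1}^kW(x_v:v\in V_i)\,W(y_v:v\in V_i)\in\cP_{2n}(p-2),
\]
so that $D\Pi=0$. For $h\in\cP_{2n}(p-2)$, let $\Theta(h)$ be the coefficient of $\prod_v(x_vy_v)^{p-2}$ in $h\Pi$. The form $\Theta$ is a tensor product of $2k$ forms. Each of them sends $h_1(x_1)\cdots h_{p-1}(x_{p-1})$, up to a fixed sign, to the determinant of the coefficient matrix of $h_1,\ldots,h_{p-1}$. Applying $D$ multiplies this determinant by the trace of $d/dx$ on $\cP_1(p-2)$, which is zero. Thus $\Theta$ is invariant.

Expanding the Vandermonde determinant shows that the coefficient of $(x_1\cdots x_{p-1})^{p-2}$ in $W(x_1,\ldots,x_{p-1})^2$ is $\pm(p-1)!$. Hence
\begin{equation}\label{second}
\Theta(\Pi)=((p-1)!)^{2k}\ne0.
\end{equation}
By Lemma \ref{rankone}, \eqref{first} and \eqref{second},
\[
\Theta(f)\,\Omega(\Pi)=\Theta(\Pi)\,\Omega(f)\ne0,
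\]
and in particular $\Theta(f)\ne0$.

The polynomial $f\Pi$ is a multiple of the reduction of the homogeneous integer polynomial
\[
P=F_H\prod_{i=1}^kW(x_v:v\in V_i).
\]
So $P$ contains, with nonzero coefficient, a monomial whose exponents are all at most $p-2$. Given lists of size $p-1$, regard the colours as rational numbers. The Combinatorial Nullstellensatz provides a choice from the lists at which $P\ne0$. This is a proper colouring of $H$ which is injective on each $V_i$.
\end{proof}

\section{Proofs of Corollaries \ref{stars}--\ref{conflicts} and Theorem \ref{main}}

For a nonempty vertex set $K$ of a graph, let $\delta(K)$ be the minimum degree of the subgraph induced on $K$, and put
\[
s(K)=2\delta(K)-|K|.
\]
Isolated vertices left by the operations are discarded without comment.

\begin{lemma}\label{remove}
Let $H$ have maximum degree at most $\Delta$. If $2\Delta-s(K)<p$, then {\rm (R1)} and {\rm (R2)} can turn $H$ into $H-K$.
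\end{lemma}

\begin{proof}
Each vertex of $K$ has at most $\Delta-\delta(K)$ neighbours outside $K$, and
\[
|K|+2(\Delta-\delta(K))=2\Delta-s(K)\le p-1.
\]
So (R2) applies to $K$. Afterwards each edge meeting $K$ has degree sum at most $2\Delta-\delta(K)\le2\Delta-s(K)$, and (R1) deletes it.
\end{proof}

\begin{lemma}\label{dense}
If $N(v)$ contains no independent set of size $k+1$, then some nonempty set $K$ has
\[
s(K)\ge\frac{d(v)}{2^k-1}-1.
\]
\end{lemma}

\begin{proof}
If $d(v)=0$, take $K=\{v\}$. Otherwise it suffices to prove the following claim for the graph induced on $N(v)$, because adding $v$ to a nonempty subset of $N(v)$ raises $s$ by one.

\emph{A graph with $n\ge1$ vertices and independence number at most $k$ has a nonempty set $K$ with $s(K)+2\ge n/(2^k-1)$.}

We argue by induction on $k$. Let $t$ be the maximum degree of the complement. The whole vertex set has $s+2=n-2t$, which is enough if
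\[
t\le\frac{2^{k-1}-1}{2^k-1}\,n.
\]
This inequality holds when $k=1$, as then $t=0$. If it fails, take a vertex with $t$ non-neighbours. They induce a graph of independence number at most $k-1$, so they contain a set $K$ with
\[
s(K)+2\ge\frac t{2^{k-1}-1}>\frac n{2^k-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{stars}]
Put $c=2^k-1$ in case (i) and $c=k$ in case (ii). Note that $p>2$. Let $J$ be a nonempty induced subgraph of $H$, and let $v$ be a vertex of maximum degree $\Delta'$ in $J$. Then $J$ has a set $K$ with $s(K)\ge\Delta'/c-1$. In case (i) this is Lemma \ref{dense}. In case (ii) take a clique through $v$ of order at least $\Delta'/k+1$. Since
\[
2\Delta'-s(K)\le\Bigl(2-\frac1c\Bigr)\Delta'+1<p,
\]
Lemma \ref{remove} turns $J$ into a smaller induced subgraph of $H$. By induction $H$ is $p$-reducible, and Theorem \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mixed}]
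If $p=2$, then $H$ has no edges. Otherwise apply (R2) to the vertex set of each component of the first graph. What remains has maximum degree at most $e$ and is deleted by (R1). So Theorem \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conflicts}]
Form a graph $H$ on $E(G)$ by joining two edges if they are in conflict or share an end on the second side. Corollary \ref{mixed} applies to $H$ with $m=b$. The stars at the vertices of the first side are disjoint sets of size at most $p-1$, and we turn them into cliques.
\end{proof}

The following monotonicity was observed by Fellows \cite{Fe}.

\begin{lemma}\label{mono}
A strongly $r$-colourable graph is strongly $(r+1)$-colourable.
\end{lemma}

\begin{proof}
Given disjoint sets of size at most $r+1$, omit one vertex from each set of size $r+1$ and take an $r$-colouring for the new sets. The vertices of one colour, other than the omitted ones, form an independent set $I$. It meets each given set at most once and meets all those of size $r+1$. Now remove $I$ from the given sets, take an $r$-colouring for the sets so obtained, and give $I$ a new colour.
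\end{proof}

No prime lies in the interval $(5\Delta/3+1,\,2\Delta+1]$ when $\Delta=4$, so this degree needs a separate argument.

\begin{lemma}\label{four}
A claw-free graph $H$ of maximum degree at most $4$ is strongly $7$-colourable.
\end{lemma}

\begin{proof}
Call a component of $H$ \emph{large} if it has at least $7$ vertices. We first show that $H-U$ is $7$-reducible whenever $U$ meets every large component. It is enough to turn each nonempty connected induced subgraph $J$ of $H-U$ into a smaller induced subgraph.

If $J$ has at most $6$ vertices, apply (R2) to its whole vertex set. Otherwise $J$ is a proper part of a large component, so some vertex $a$ of $J$ has a neighbour $u$ in $H$ outside $J$. Thus $a$ has degree at most $3$ in $J$. There are three possibilities.
\begin{itemize}
\item If $a$ has degree at most $2$ in $J$, then (R1) deletes all edges at $a$.
\item If $a$ has degree $3$ and has a neighbour $b$ of degree at most $3$ in $J$, then (R1) deletes first $ab$ and then the other edges at $a$.
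\item Otherwise $a$ has three neighbours of degree $4$ in $J$. None of them is adjacent to $u$, so they are pairwise adjacent because $H$ is claw-free. Together with $a$ they form a clique $K$ with $s(K)=2$, and Lemma \ref{remove} applies.
\end{itemize}
This proves the assertion.

Now let disjoint sets of size at most $7$ be given. As in the proof of Theorem \ref{criterion}, we may assume that they partition the vertex set into parts of size $7$. Any $j$ large components meet at least $j$ parts. By Hall's theorem we can choose a vertex $u_C$ in each large component $C$ so that these vertices lie in distinct parts. Let $U$ be the set of the chosen vertices.

By Theorem \ref{criterion}, $H-U$ is strongly $6$-colourable. Applying this to six vertices outside $U$ from each part, we obtain an independent transversal. Among all independent transversals of $H$, choose $I$ with $|I\cap U|$ largest.

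Suppose that $I$ misses a large component $C$. Then we may replace by $u_C$ the vertex of $I$ lying in the part of $u_C$. The replaced vertex is not in $U$, so $|I\cap U|$ increases, a contradiction. Hence $I$ meets every large component, and $H-I$ is strongly $6$-colourable. We use the seventh colour on $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The second assertion is Corollary \ref{stars}(i) with $k=2$, and the asymptotic bound follows from it by the prime number theorem.

For $\Delta=4$, the first assertion follows from Lemmas \ref{four} and \ref{mono}. For $\Delta\ne4$ it suffices, by Lemma \ref{mono}, to find a prime $p$ with
\[
\frac{5\Delta}3+1<p\le2\Delta+1.
\]
For $\Delta\le14$ such primes are listed below.
\[
\begin{array}{c|ccccccccc}
\Delta&1&2&3&5&6,7&8,9&10&11,12,13&14\\\hline
p&3&5&7&11&13&17&19&23&29
\end{array}
\]
For $\Delta\ge15$ put $n=\lfloor5\Delta/3\rfloor+1$. J. Nagura \cite{N} proved that for every $n\ge25$ there is a prime $p$ with $n<p\le6n/5$. This prime satisfies $p\ge n+1>5\Delta/3+1$ and $p\le2\Delta+6/5$, as required.
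\end{proof}

\section{An Extension of Corollary \ref{stars}}

A graph is \emph{inductively $k$-independent} if every nonempty induced subgraph has a vertex whose neighbourhood in that subgraph contains no independent set of size $k+1$. Every $K_{1,k+1}$-free graph has this property. Chordal graphs have it with $k=1$, because they have simplicial vertices. Intersection graphs of disks in the plane have it with $k=5$, as one sees by considering a smallest disk.

\begin{theorem}\label{inductive}
Let $H$ be an inductively $k$-independent graph of maximum degree $\Delta\ge1$, where $k\ge1$. Then $H$ is strongly $(p-1)$-choosable for every prime
\begin{equation}\label{bound}
p>2\Delta+1-\frac{\Delta+1}{2^k}.
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{bound} we have $p>2$. In a nonempty induced subgraph $J$ of $H$, take a vertex $v$ as in the definition. If $d(v)+\Delta\le p-1$, then (R1) turns $J$ into $J-v$. Otherwise $d(v)\ge p-\Delta$, and Lemma \ref{dense} gives a set $K$ with
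\[
2\Delta-s(K)\le2\Delta+1-\frac{p-\Delta}{2^k-1}<p,
\]
the last inequality being equivalent to \eqref{bound}. Lemma \ref{remove} then turns $J$ into $J-K$. By induction $H$ is $p$-reducible, and Theorem \ref{criterion} applies.
\end{proof}

\begin{corollary}
Conjecture \ref{conj} holds for all chordal graphs. For each fixed $k$, it holds for all inductively $k$-independent graphs of sufficiently large maximum degree.
\end{corollary}

\begin{proof}
By Theorem \ref{inductive} and Lemma \ref{mono}, we need a prime $p\le2\Delta+1$ satisfying \eqref{bound}. For $k=1$ this inequality reads $p>(3\Delta+1)/2$. We take $p=7$ when $\Delta=4$, and the prime from the proof of Theorem \ref{main} otherwise. For fixed $k$ and large $\Delta$, the prime number theorem supplies $p$.
\end{proof}

\end{document}
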